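\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\LL}{\mathscr L}
\newcommand{\DD}{\mathscr D}
\newcommand{\QQ}{\mathscr Q}
\newcommand{\TT}{\mathscr T}
\newcommand{\ee}{\mathrm e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
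\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\title[The Bochner inequality for harmonic maps]{The Bochner inequality and second order regularity of harmonic maps between singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
H.-C. Zhang and X.-P. Zhu proved that harmonic maps from Alexandrov spaces into non-positively curved metric spaces are locally Lipschitz. N. Gigli, and A. Mondino and D. Semola, extended this to $\RCD(K,N)$ domains, and Gigli asked whether the Eells--Sampson inequality for the energy density holds there. We prove that it does, with a Hessian term, and with the exact curvature term for every upper curvature bound of the target. In particular, the energy density and the pull-back metric have square integrable derivatives. We deduce a Lipschitz estimate with an explicit constant, of optimal order in the dimension.\\[6pt]
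Mathematics Subject Classification (2020)\ \ \ \ 58E20, 53C23
\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a smooth harmonic map from a Riemannian manifold with Ricci curvature $\gs K$ to one with sectional curvature $\ls\kappa$. Denote by $\pi_u$ the pull-back of the target metric and by $|du|^2=\tr\pi_u$ the energy density. The formula found by J. Eells and J. H. Sampson \cite{es} in 1964 gives
\begin{equation}\label{es}
\tfrac12\Delta|du|^2\gs|\nabla du|^2+K|du|^2-\kappa\big(|du|^4-|\pi_u|^2\big).
\end{equation}
Here and below, all norms of tensors are Hilbert--Schmidt norms. The classical gradient estimates, Liouville theorems and Schwarz lemmas for harmonic maps rest on \eqref{es}. This paper proves \eqref{es} when neither the domain nor the target is smooth.

\subsection{Harmonic maps between singular spaces and Lipschitz continuity}$\ $

N. Korevaar and R. Schoen \cite{ks} defined an energy for maps into metric spaces, and showed that minimizers from a smooth domain into a $\CAT(0)$ (or NPC) space are locally Lipschitz. For Alexandrov domains, H\"older continuity is due to J. Jost \cite{jost} and F. H. Lin \cite{lin}. Lin's problem of Lipschitz continuity was solved by the following theorem.

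\begin{thm}[Zhang--Zhu \cite{zz}]\label{thm-zz}
Let $u$ be a harmonic map into a $\CAT(0)$ space, defined on a bounded domain $\Omega$ of an $n$-dimensional Alexandrov space with curvature $\gs k$, $k\ls0$. If $B_q(2R)\subset\Omega$ and $R\ls1$, then $u$ is Lipschitz on $B_q(R/16)$ with constant
$$C(n,k,R)\Big(\big(\textstyle\fint_{B_q(R)}|du|^2\big)^{1/2}+{\rm osc}_{B_q(R)}u\Big).$$
\end{thm}

Such an Alexandrov space is an $\RCD((n-1)k,n)$ space \cite{pet,zz10}. Gigli \cite{g23} and Mondino--Semola \cite{ms} extended Theorem \ref{thm-zz} to all $\RCD(K,N)$ domains. Recently L. Gennaioli \cite{gen}, building on \cite{ggzz}, proved Lipschitz continuity for maps from such domains into balls of radius less than $\pi/(2\sqrt\kappa)$ in $\CAT(\kappa)$ spaces, $\kappa>0$. The heat flow is treated in \cite{hzz}. The constants in these works are not explicit.

\subsection{The Bochner inequality and main results}$\ $

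The following problem is posed in the introduction of \cite{g23}.

\begin{ques}[Gigli \cite{g23}]\label{ques}
Does every harmonic map from a domain of an $\RCD(K,N)$ space to a $\CAT(0)$ space satisfy $\frac12\Delta|du|^2\gs K|du|^2$?
\end{ques}

Two kinds of partial results are available. For \emph{smooth} domains, B. Freidin \cite{fr} and Freidin--Zhang \cite{fz} proved \eqref{es} without the Hessian term. On the other hand, Zhang--Zhong--Zhu \cite{zzz} found an inequality for the \emph{pointwise Lipschitz constant}
$$\Lip u(x):=\limsup_{y\to x}\frac{d_Y(u(x),u(y))}{d(x,y)},$$
with $|\nabla\Lip u|^2$ in place of the Hessian term. Versions of it hold on $\RCD$ domains \cite{g23,ms,ggzz,gen}. These come from the Hopf--Lax method of \cite{zz}, which maximizes over directions. So they concern the largest eigenvalue of $\pi_u$, whereas Question \ref{ques} concerns its trace. A further difficulty, pointed out in \cite{ms}, is that no Hessian has been available for these maps.

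In Definition \ref{def-hess} we define $|\nabla du|^2$ as the sum of a tangential part $|\nabla^\top du|^2$ and a normal part $|\nabla^\perp du|^2$. For a smooth map between Riemannian manifolds this is the usual squared norm of the second fundamental form. Our main result answers Question \ref{ques} and recovers every term of \eqref{es}.

\begin{thm}\label{main}
Let $\Omega$ be an open subset of an $\RCD(K,N)$ space $X$ of essential dimension $n$, where $1<N<\infty$. Let $Y$ be a complete, locally $\CAT(\kappa)$ space, $\kappa\in\R$, and let $u:\Omega\to Y$ be a continuous harmonic map. Then $u$ is locally Lipschitz, $|du|$ and $\pi_u$ are of class $W^{1,2}_{\rm loc}$, and $|\nabla du|\in L^2_{\rm loc}(\Omega)$. In the weak sense on $\Omega$,
\begin{equation}\label{bochner}
\tfrac12\Delta|du|^2\gs|\nabla du|^2+\frac{|\tr\nabla^\top du|^2}{N-n}+K|du|^2-\kappa\big(|du|^4-|\pi_u|^2\big).
\end{equation}
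Moreover, almost everywhere,
\begin{equation}\label{kato}
|\nabla^\top du|^2+\frac{|\tr\nabla^\top du|^2}{N-n}\gs\frac N{N-1}\big|\nabla|du|\big|^2 .
\end{equation}
If $N=n$, the trace vanishes and the quotient is read as $0$.
\end{thm}

\begin{rem}
(1) Continuity is automatic if $Y$ is $\CAT(0)$ \cite{jost,lin,guo}, and also if $Y$ is $\CAT(\kappa)$, $\kappa>0$, and the image lies in a ball of radius less than $\pi/(2\sqrt\kappa)$ \cite{ggzz}. In general it cannot be dropped, as the minimizer $x/|x|:\R^3\to\mathbb S^2$ shows.

(2) Equality holds in \eqref{bochner} for smooth harmonic maps from $N$-manifolds with ${\rm Ric}=K$ into space forms of curvature $\kappa$. Equality holds in \eqref{kato} for the function with $u'(r)=r^{1-N}$ on the half-line with measure $r^{N-1}dr$.

(3) To our knowledge, the Hessian term and the Sobolev regularity of $\pi_u$ are new for general $\CAT(0)$ targets even when $X=\R^n$.
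\end{rem}

The Hessian term allows us to use cut-off functions as in S. Y. Cheng's estimate \cite{cheng}. This gives an explicit form of Theorem \ref{thm-zz}. Put $K^-=\max\{-K,0\}$.

\begin{thm}\label{grad}
In the setting of Theorem \ref{main}, let $R(x):={\rm dist}(x,X\setminus\Omega)\in(0,\infty]$.

{\rm(i)} If $Y$ is $\CAT(0)$ and $d_Y(u,o)\ls\rho$ on $\Omega$ for some $o\in Y$, then for a.e.\ $x\in\Omega$
$$|du|(x)\ls\Big(\frac{\sqrt N+4}{R(x)}+\sqrt{K^-}\Big)\sqrt{\rho^2-d_Y^2(u(x),o)} .$$

{\rm(ii)} If $\kappa<0$ and $|\pi_u|^2\ls(1-\theta)|du|^4$ a.e.\ for some $\theta>0$, then for a.e.\ $x\in\Omega$
$$|du|(x)\ls\Big(\frac{\sqrt N+4}{R(x)}+\sqrt{K^-}\Big)\frac1{\sqrt{\theta|\kappa|}} .$$
In both cases the same bound holds for $\Lip u(x)$ at every $x\in\Omega$.
\end{thm}

\begin{rem}
For $n\gs2$, part (i) shows that the map in Theorem \ref{thm-zz} is Lipschitz on $B_q(R/4)$ with constant
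$$\Big(\frac{2(\sqrt n+4)}R+\sqrt{(n-1)|k|}\Big)\,{\rm osc}_{B_q(R)}u .$$
The identity map of the unit ball of $\R^N$ shows that $\sqrt N+4$ cannot be lowered below $\sqrt N$ in (i). We do not know whether the additive constant can be removed. The order $\sqrt N$ is also optimal for $\Lip u$, since the harmonic extension of ${\rm sign}(x_1)$ to that ball has gradient $\sim\sqrt{2N/\pi}$ at the origin. Part (ii) is a Schwarz lemma for maps of bounded dilatation, in the tradition of \cite{gh}. It is an equality for the identity map of hyperbolic space.
\end{rem}

Our proof does not use the Hopf--Lax method or the Lipschitz theorems quoted above. When $\kappa=0$, the idea is to compute the Laplacian of
$$E_t(x)=\int p_t(x,y)\,d_Y^2\big(u(x),u(y)\big)\,d\m(y),$$
where $p_t$ is the heat kernel. Approximate energies of this type go back to Jost and Sturm \cite{jost,st05}. The difficult term pairs the gradient of $p_t$ with that of $d_Y^2$. For each fixed $x$, we express it through the linear heat flow of an $\R^n$-valued function $w_x$, to which the scalar Bakry--\'Emery estimates apply. The Hessian is recovered from the amounts lost in these estimates.

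\subsection{Organization of the paper}$\ $

Section 2 collects facts on the domain and the target, and Section 3 treats the linear heat flow. In Section 4 we construct $w_x$ and define the Hessian. In Section 5 we compute the Laplacian of $E_t$ and deduce Lipschitz continuity. Theorems \ref{main} and \ref{grad} are proved in Section 6.

\section{Preliminaries}

\subsection{Basic concepts on $\RCD(K,N)$ spaces}$\ $

Throughout, $(X,d,\m)$ is an $\RCD(K,N)$ space with $1<N<\infty$, with full support and more than one point. We write $d_x=d(x,\cdot)$ and often omit $d\m$. The space is proper, geodesic and locally doubling, and it supports a local $(1,1)$-Poincar\'e inequality.

We use the calculus of \cite{g18}. The tangent module has constant dimension $n\ls N$ \cite{bs}. We fix a Borel orthonormal frame, so that vector fields and tensors become Borel functions with values in $\R^n$ and its tensor powers. Each $f\in D(\Delta)$ has a symmetric Hessian $\nabla^2f\in L^2$, depending continuously on $f\in D(\Delta)$. If $f,h\in D(\Delta)$ are Lipschitz, then $\ip{\nabla f}{\nabla h}\in W^{1,2}$ and
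\begin{equation}\label{leibniz}
\nabla\ip{\nabla f}{\nabla h}=\nabla^2f\,\nabla h+\nabla^2h\,\nabla f .
\end{equation}

For $f\in W^{1,2}_{\rm loc}(\Omega)$ put $\LL_f(\phi):=-\int\ip{\nabla f}{\nabla\phi}$. Given $h\in L^1_{\rm loc}$, the weak inequality $\Delta f\gs h$, also written $\LL_f\gs h$, means that $\LL_f(\phi)\gs\int h\phi$ for $0\ls\phi\in\Lip_c(\Omega)$. Then $\LL_f-h\m$ is a nonnegative Radon measure. By approximation, the inequality can be tested with any bounded, nonnegative, compactly supported $\phi\in W^{1,2}$.

\begin{fact}\label{fact-rcd}
{\rm(1) (\cite{mn})} If $Z$ is a compact subset of an open set $U$, there is $\zeta\in\Lip_c(U)$ with $0\ls\zeta\ls1$, $\zeta=1$ on $Z$ and $\Delta\zeta\in L^\infty$.

{\rm(2) (\cite{g15})} $\LL_{d_x^2}\ls2N+2\sqrt{NK^-}\,d_x$ for every $x\in X$.

{\rm(3) (see \cite{gv})} If $f\in W^{1,2}_{\rm loc}$ is continuous and $|\nabla f|\ls L$ a.e.\ near $x$, then $f$ is $L$-Lipschitz near $x$.
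\end{fact}

\subsection{Spaces with curvature $\ls\kappa$}$\ $

We refer to \cite{bh}. Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$, and let $\cs=\sn'$. Define
$$G(r):=4\sn^2(r/2),\qquad\lambda(r):=\cs^{-2}(r/2),\qquad F(r):=\frac4\kappa\log\lambda(r),\qquad\ell(r):=\lambda(r)\sn r,$$
with $F(r)=r^2$ if $\kappa=0$. Then
\begin{equation}\label{trig}
G'=2\sn,\qquad F'=2\ell,\qquad2\cs=2-\kappa G,\qquad\lambda=(1-\kappa G/4)^{-1},\qquad\sn^2=G/\lambda .
\end{equation}
For a triangle in the model plane with sides $a,b,c$ and angle $\vartheta$ opposite to $c$, the law of cosines reads
\begin{equation}\label{cosine}
G(c)=G(a-b)+4\sn a\,\sn b\,\sin^2(\vartheta/2).
\end{equation}

Let $Y_0\subset Y$ be a convex open ball which is $\CAT(\kappa)$ and satisfies $|\kappa|\,{\rm diam}^2Y_0\ls1/25$. Then $|\kappa|F\ls1/20$ for all distances in $Y_0$. We write $|pq|=d_Y(p,q)$. The tangent cone $T_pY$ is the Euclidean cone over the space of directions at $p$, and we denote its distance by $|\xi-\eta|$. For $p,q\in Y_0$, let $\Log_pq\in T_pY$ be the vector of length $\ell(|pq|)$ in the direction of the geodesic $pq$. In the model space, $\Log_p$ is stereographic projection.

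\begin{lem}\label{lem-log}
Let $p,q,q'\in Y_0$ and $f:=F(|\cdot q|)-F(|\cdot q'|)$. Then
\begin{align}
|\Log_pq-\Log_pq'|^2&\ls\lambda(|pq|)\,\lambda(|pq'|)\,G(|qq'|),\label{log1}\\
\lim_{r\to0}\Lip\big(f|_{B_p(r)}\big)&\ls2\,|\Log_pq-\Log_pq'|.\label{log2}
\end{align}
\end{lem}

\begin{proof}
Let $a=|pq|$, $b=|pq'|$, and let $\vartheta$ be the angle at $p$. Since $(\ell(a)-\ell(b))^2=\lambda(a)\lambda(b)G(a-b)$, the left side of \eqref{log1} is $\lambda(a)\lambda(b)$ times the right side of \eqref{cosine}. The angle $\vartheta$ is at most the comparison angle, and \eqref{log1} follows.

By the first variation formula \cite[II.3.6]{bh}, the right derivative of $f$ along a unit speed geodesic leaving $p'$ in direction $\xi$ is
$$-2\ip{\Log_{p'}q}{\xi}+2\ip{\Log_{p'}q'}{\xi}.$$
The function $\ip{\cdot}{\xi}$ is $1$-Lipschitz on the cone, by the triangle inequality for angles. So this derivative is at most $2|\Log_{p'}q-\Log_{p'}q'|$ in absolute value. This bound is upper semi-continuous in $(p',q,q')$, because angles are \cite[II.3.3]{bh}. Small balls are convex, and \eqref{log2} follows.
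\end{proof}

\section{Analysis on $\RCD$ spaces}

\subsection{The heat kernel}$\ $

Let $P_t=\ee^{t\Delta}$, with kernel $p_t$; we have $P_t1=1$. All times below lie in a bounded interval. By \cite{jlz},
\begin{equation}\label{gauss}
\frac{\ee^{-d^2(x,y)/3t}}{C\,\m(B_x(\sqrt t))}\ls p_t(x,y),\qquad
p_t(x,y)+\sqrt t\,|\nabla p_t(x,\cdot)|(y)\ls\frac{C\,\ee^{-d^2(x,y)/5t}}{\m(B_x(\sqrt t))}.
\end{equation}
It follows that
\begin{equation}\label{kernel}
p_t+\sqrt t\,|\nabla p_t|+t|\partial_tp_t|+t^2|\partial^2_tp_t|\ls Cp_{2t},\qquad d^{\,j}p_t\ls C_jt^{j/2}p_{2t}\quad(j\gs0).
\end{equation}
For the time derivatives, use $\partial_tp_t(x,y)=-\int\ip{\nabla p_{t/2}(x,\cdot)}{\nabla p_{t/2}(y,\cdot)}$ and $\partial_t^2p_t(x,y)=\int\Delta p_{t/2}(x,\cdot)\,\Delta p_{t/2}(y,\cdot)$. If $x$ stays in a compact set and $d(x,y)\gs c>0$, then $p_t$ and $\nabla p_t$ are $O(t^j)$ for every $j$.

Let $\TT$ be the space of $f\in D(\Delta)$ such that $f$ and $\Delta f$ are bounded, Lipschitz and in $W^{1,2}$. It contains $P_t(L^2\cap L^\infty)$. Hence it is dense in $W^{1,2}$, and its gradients generate the tangent module.

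\subsection{The defect in the Bakry--\'Emery estimate}$\ $

We shall evaluate $\nabla P_tw$ at a point $x$ while $w$ itself depends on $x$, so we must fix representatives. For each $t$, choose a jointly Borel version $a_t(x,y)$ of $\nabla p_t(\cdot,y)(x)$ with $|a_t|\ls Ct^{-1/2}p_{2t}$ everywhere, and set
$$\nabla P_tw(x):=\int a_t(x,y)w(y)\,d\m(y).$$
Likewise, $P_tw$ and $\Delta P_tw$ are defined everywhere by the kernels $p_t$ and $\partial_tp_t$. Put
$$\DD_t(w):=\ee^{-2Kt}P_t|\nabla w|^2-|\nabla P_tw|^2,\qquad\QQ(w):=|\nabla^2w|^2+\frac{(\tr\nabla^2w-\Delta w)^2}{N-n}.$$
If $N=n$, then $\tr\nabla^2w=\Delta w$ \cite{han} and the last term is omitted. In all cases $|\Delta w|^2\ls N\QQ(w)$. For $\R^n$-valued $w$, we denote by $dw$ the matrix whose rows are the gradients of the components, and we sum $\DD_t$ and $\QQ$ over the components.

\begin{lem}\label{lem-be}
Fix $r,t>0$. Outside a null set independent of $w$, every $w\in W^{1,2}(X,\R^n)$ satisfies
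\begin{align}
|dP_tw|&\ls\ee^{-Kt}P_t|dw|,\label{be1}\\
\DD_t(w)&\gs2\int_0^t\ee^{-2K(t-s)}P_{t-s}\QQ(P_sw)\,ds,\label{be2}\\
\DD_{r+t}(w)&\gs\ee^{-2Kr}P_r\DD_t(w).\label{be3}
\end{align}
\end{lem}

\begin{proof}
For a fixed scalar $w\in\TT$, the three inequalities hold almost everywhere. The first is Savar\'e's estimate \cite{sav}. The second follows from Han's Bochner inequality \cite{han},
$$\tfrac12\Delta|\nabla f|^2\gs\ip{\nabla f}{\nabla\Delta f}+K|\nabla f|^2+\QQ(f)\qquad(f\in\TT),$$
by differentiating $\ee^{-2K(t-s)}\int(P_{t-s}\phi)|\nabla P_sw|^2$ in $s$, for $\phi\gs0$. The third follows from the identity $\DD_{r+t}(w)=\ee^{-2Kr}P_r\DD_t(w)+\DD_r(P_tw)$.

Discard the null sets belonging to a countable family in $\TT$ that is dense in $W^{1,2}$. At any remaining point, all terms are continuous in $w\in W^{1,2}$, except possibly the right side of \eqref{be2}. That term is lower semi-continuous by Fatou's lemma. This proves the scalar case. For vector-valued $w$, sum over the components, using Minkowski's inequality in \eqref{be1}.
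\end{proof}

The defect $\DD_t$ also controls single directional derivatives. Write $\Var_t(z):=P_t|z|^2-|P_tz|^2$.

\begin{lem}\label{lem-comm}
Let $f\in\TT$ and $L>0$. There is $C$ such that, for each $t\ls1$, we have $\int_X\DD_t(f)\ls Ct$, and the following holds outside a null set. For every $w\in W^{1,2}(X,\R^n)$ with $|dw|\ls L$, the function $z:=dw(\nabla f)$ satisfies
$$\big|dP_tw(\nabla f)-P_tz\big|+\Var_t(z)+\Big||dP_tw(\nabla f)|^2-P_t|z|^2\Big|\ls C\big(t+\DD_t(w)+\DD_t(f)\big).$$
\end{lem}

\begin{proof}
We have $\int\DD_t(f)=\ee^{-2Kt}\|\nabla f\|_2^2-\|\nabla P_tf\|_2^2\ls Ct$, because $f\in D(\Delta)$.

For the pointwise bound we may assume that $w$ is scalar. Let $h=w\pm f$. At the points given by Lemma \ref{lem-be}, $\DD_t$ is a nonnegative quadratic form, so $\DD_t(h)\ls2\DD_t(w)+2\DD_t(f)$. Since $|\nabla h|$ is bounded, \eqref{be1} gives
$$\big||\nabla P_th|^2-P_t|\nabla h|^2\big|\ls\DD_t(h)+Ct,\qquad\Var_t(|\nabla h|^2)\ls C\Var_t(|\nabla h|)\ls C\DD_t(h).$$
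Now use $4z=|\nabla(w+f)|^2-|\nabla(w-f)|^2$ and $|\nabla P_tf-\nabla f|\ls\int_0^t|\nabla P_s\Delta f|\,ds\ls Ct$. This bounds the first two terms. The third is at most a constant times their sum.
\end{proof}

\section{Energy density and Hessian}

\subsection{Sobolev maps}$\ $

We use the Korevaar--Schoen space $W^{1,2}_{\rm loc}(\Omega,Y)$ constructed by Gigli and Tyulenev \cite{gt}. It consists of the $L^2_{\rm loc}$ maps for which the averages in \eqref{density} stay bounded in $L^1_{\rm loc}$ as $r\to0$.

\begin{fact}[\cite{gt}, with \cite{gps,dgps}]\label{fact-gt}
{\rm(1)} For any complete metric target and $u\in W^{1,2}_{\rm loc}(\Omega,Y)$, the limit
\begin{equation}\label{density}
e_u(x):=(n+2)\lim_{r\to0}\fint_{B_x(r)}\frac{d_Y^2(u(x),u(y))}{r^2}\,d\m(y)
\end{equation}
exists a.e.\ and in $L^1_{\rm loc}$. For Euclidean targets it equals $|du|^2$.

{\rm(2)} Let $Y$ be locally $\CAT(\kappa)$ and let $u$ be continuous. There is a Borel field $A_x$ of nonnegative symmetric $n\times n$ matrices with $e_u(x)=|A_x|^2$ such that, for each Lipschitz $f:Y\to\R$, we have $f\circ u\in W^{1,2}_{\rm loc}$ and
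\begin{equation}\label{chain}
|\ip{\nabla(f\circ u)(x)}{\xi}|\ls\Lip(f)\,|A_x\xi|\qquad\text{for a.e.\ $x$ and all }\xi\in\R^n.
\end{equation}

{\rm(3)} The seminorm $|A_x\xi|$ is the metric differential of $u$. Thus, if $u$ is locally Lipschitz, then at a.e.\ $x$ the tangent cone of $X$ is $\R^n$, and every blow-up limit of $r^{-1}d_Y(u(x),u(\cdot))$ equals $\xi\mapsto|A_x\xi|$ up to an orthogonal transformation.
\end{fact}

We put $\pi_u:=A^2$ and $|du|:=\sqrt{e_u}$. On an Alexandrov space, $\int e_u$ is the energy used in \cite{zz}. By locality of gradients and separability of $u(\Omega)$, the constant $\Lip(f)$ in \eqref{chain} can be replaced by $\lim_{r\to0}\Lip(f|_{B_{u(x)}(r)})$.

Let $u$ be as in (2). The following \emph{local setting} is used up to the end of Section 6.2. Given $x_0\in\Omega$, choose $B=B_{x_0}(r_0)$ with $B_{x_0}(20r_0)\subset\subset\Omega$ and $u(\overline B)\subset Y_0$, where $Y_0$ is as in Section 2.2. Let $B'=B_{x_0}(r_0/2)$, and fix $\chi\in\Lip_c(B)$ with $0\ls\chi\ls1$ and $\chi=1$ on $B'$. We abbreviate
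$$F_x(y)=F(x,y):=F\big(d_Y(u(x),u(y))\big),$$
and similarly for $G$ and $\lambda$. Constants $C$ may depend on these data and on the fixed subsets and test functions in use. They never depend on the times or on the points.

\begin{lem}\label{lem-mom}
If $u$ is Lipschitz on $B$, then for a.e.\ $x\in B'$, as $t\to0$,
\begin{gather*}
t^{-1}P_t(\chi G_x)(x)\to2e_u(x),\qquad t^{-1}P_t(\chi G_xe_u)(x)\to2e_u^2(x),\\
t^{-2}P_t(\chi G^2_x)(x)\to4\big(e_u^2+2|\pi_u|^2\big)(x),
\end{gather*}
and the three quotients are uniformly bounded.
\end{lem}

\begin{proof}
(Compare \cite{ms} for the first limit.) Boundedness follows from $G_x\ls Cd_x^2$ and \eqref{kernel}. Rescale $X$ by $t^{-1/2}$ at a point as in Fact \ref{fact-gt}(3). The heat kernels converge to the Euclidean one \cite{aht}, and the tails are controlled by \eqref{gauss}. So the first and third quotients tend to the expectations of $|A_x\xi|^2$ and $|A_x\xi|^4$, where $\xi$ is a centered Gaussian vector with covariance $2I$. These are the stated values. The second limit follows from the first at Lebesgue points of $e_u$.
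\end{proof}

\subsection{Linearization at a point}$\ $

\begin{lem}\label{lem-lin}
There is a Borel map $(x,q)\mapsto\Lambda_x(q)\in\R^n$ on $B\times u(\overline B)$ such that, for each $y\in B$,
\begin{equation}\label{lin1}
\nabla F_y(x)=-2A_x\Lambda_x(u(y))\qquad\text{for a.e.\ }x\in B,
\end{equation}
and, for all $x,q,q'$, we have $\Lambda_x(u(x))=0$ and
\begin{equation}\label{lin2}
|\Lambda_x(q)-\Lambda_x(q')|\ls|\Log_{u(x)}q-\Log_{u(x)}q'|.
\end{equation}
For each $x\in B$, almost everywhere on $B$,
\begin{equation}\label{lin3}
d(\Lambda_x\circ u)^Td(\Lambda_x\circ u)\ls\lambda_x^2\,\pi_u,\qquad|d(\Lambda_x\circ u)|^2\ls e_{\Log_{u(x)}\circ u}\ls\lambda_x^2\,e_u .
\end{equation}
\end{lem}

\begin{proof}
Let $D$ be a countable dense subset of $u(\overline B)$. For $q\in D$, let $b(\cdot,q)$ be a Borel version of the gradient of $F(d_Y(u,q))$. We apply the localized form of \eqref{chain}, together with $F'=2\ell$ and \eqref{log2}. For $x$ outside one null set, all $q,q'\in D$ and all $\xi\in\R^n$, this gives
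\begin{gather*}
|\ip{b(x,q)}{\xi}|\ls2|\Log_{u(x)}q|\,|A_x\xi|,\\
|\ip{b(x,q)-b(x,q')}{\xi}|\ls2|\Log_{u(x)}q-\Log_{u(x)}q'|\,|A_x\xi| .
\end{gather*}
By the first inequality, $b(x,q)=-2A_x\Lambda_x(q)$ for a unique $\Lambda_x(q)$ in the range of $A_x$, and $|\Lambda_x(q)|\ls|\Log_{u(x)}q|$. The second gives \eqref{lin2} on $D$. By \eqref{log1}, $\Lambda_x$ extends continuously to $u(\overline B)$. On the null set we put $\Lambda_x=0$.

If $D\ni q_j\to u(y)$, then \eqref{log1}, \eqref{log2} and \eqref{chain} show that $b(\cdot,q_j)\to\nabla F_y$ a.e. This proves \eqref{lin1}. By \eqref{log1}, the Lipschitz constants of $\Log_{u(x)}$ and $\Lambda_x$ on small balls about $u(y)$ are at most $\lambda_x(y)+o(1)$. Hence the first part of \eqref{lin3} follows from \eqref{chain}, applied to $\ip{\Lambda_x}{\eta}$ for a countable dense set of unit vectors $\eta$. The second part follows from \eqref{density} and \eqref{lin2}.
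\end{proof}

We now define
\begin{equation}\label{wx}
w_x:=\chi\cdot(\Lambda_x\circ u)\in W^{1,2}(X,\R^n).
\end{equation}
These functions are uniformly bounded, and $|dw_x|\ls\chi\lambda_x|du|+C|\nabla\chi|$. The map $x\mapsto w_x$ is Borel into $L^2$, hence into $W^{1,2}$. So the derivatives of $w_x$ and $P_sw_x$ used below have jointly measurable versions. The same holds for $e_{\Log_{u(x)}\circ u}$, by \eqref{density}.

\subsection{The Hessian of a map}$\ $

For a smooth map, $\nabla du$ has a component tangent to the image of $du$ and a component normal to it. The first is determined by the derivative of $\pi_u$. The second measures how fast $u$ leaves the image of $du$. Both descriptions make sense in our setting. For a covector $\omega$ at $x$, put
$$|\omega|^2_*:=\sup_{\xi\in\R^n}\big(2\omega(\xi)-\pi_u(\xi,\xi)\big).$$
This equals $|\eta|^2$ if $\omega=A_x\eta$ with $\eta$ in the range of $A_x$. It is $+\infty$ if there is no such $\eta$.

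\begin{defn}\label{def-hess}
Fix $\kappa$, and let $u$ be a locally Lipschitz map into a locally $\CAT(\kappa)$ space.

(1) We say that $\pi_u$ is \emph{of class} $W^{1,2}_{\rm loc}$ if $\pi_u(\nabla f,\nabla f)\in W^{1,2}_{\rm loc}$ for all $f\in\TT$, and there is a $3$-tensor $\Gamma\in L^2_{\rm loc}$ with $\Gamma_{ijk}=\Gamma_{jik}$ such that
\begin{equation}\label{christ}
\tfrac12V\big(\pi_u(\nabla f,\nabla f)\big)=\Gamma(V,\nabla f,\nabla f)+\pi_u(\nabla^2f\,V,\nabla f)
\end{equation}
for all $f\in\TT$ and all vector fields $V$. In other words, $\nabla_i(\pi_u)_{jk}=\Gamma_{ijk}+\Gamma_{ikj}$. We then set
$$|\nabla^\top du|^2:=\sum_{i,j}|\Gamma_{ij\,\cdot}|_*^2,\qquad|\tr\nabla^\top du|^2:=\Big|\sum_i\Gamma_{ii\,\cdot}\Big|_*^2 .$$

(2) In the local setting, for $x\in B'$ let $e^\perp_x:=e_{\Log_{u(x)}\circ u}-|d(\Lambda_x\circ u)|^2\gs0$, and set
$$|\nabla^\perp du|^2(x):=\liminf_{t\to0}\frac1{2t}P_t(\chi e_x^\perp)(x).$$

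(3) Finally, $|\nabla du|^2:=|\nabla^\top du|^2+|\nabla^\perp du|^2$.
\end{defn}

The tensor $\Gamma$ is unique, since a tensor that is symmetric in its first two slots and skew in its last two is zero. The maps $\Lambda_x$ are determined for a.e.\ $x$ by \eqref{lin1} and the condition that they take values in the range of $A_x$. So (2) does not depend on $B$, $\chi$ or $D$, up to null sets.

\begin{rem}
Let $u$ be a smooth map between Riemannian manifolds. Then $\Gamma_{ijk}=\ip{(\nabla du)_{ij}}{(du)_k}$. Hence $|\nabla^\top du|$ is the norm of the projection of $\nabla du$ onto the image of $du_x$. Next, \eqref{lin1} says that $\Lambda_x$ is the projection of $\Log_{u(x)}$ onto this image, followed by a linear isometry. So $e^\perp_x$ is the energy density of the normal component of $\Log_{u(x)}\circ u$. Since $\Log$ agrees with $\exp^{-1}$ to second order,
$$e_x^\perp(\exp_x\xi)=|(\nabla du)^\perp(\xi,\cdot)|^2+O(|\xi|^3).$$
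Thus (2) gives $|(\nabla du)^\perp|^2$, and (3) is the classical $|\nabla du|^2$.
\end{rem}

\section{Lipschitz regularity}

\subsection{Harmonic maps}$\ $

A map $u\in W^{1,2}_{\rm loc}(\Omega,Y)$ is \emph{harmonic} if each point has a neighborhood $O$ such that $\int_Oe_u\ls\int_Oe_v$ for every Sobolev map $v$ that agrees with $u$ outside a compact subset of $O$. This includes the solutions of the Dirichlet problem. \emph{From now on, $u$ is as in Theorem \ref{main}.}

Minimality is used only through the next lemma. Inequalities of this type are known \cite{jost,gn,ggzz}; we give a proof covering all $\kappa$.

\begin{lem}\label{lem-sub}
For every $y\in B$ we have, on $B$,
\begin{equation}\label{sub}
\LL_{G_y}\gs(2-\kappa G_y)\,e_u,\qquad\LL_{F_y}\gs2(1-|\kappa|F_y)\,e_u .
\end{equation}
If $Y$ is $\CAT(0)$, then $\LL_{d^2_Y(u,q)}\gs2e_u$ on $\Omega$ for every $q\in Y$.
\end{lem}

\begin{proof}
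Let $q=u(y)$; for the last assertion let $\kappa=0$ and let $q$ be arbitrary. By a partition of unity, it suffices to use nonnegative Lipschitz test functions $\phi$ with small support. Put $\varrho=d_Y(u,q)$ and $\varrho_\epsilon=\varrho-\epsilon\phi\sn\varrho$ for small $\epsilon>0$. Let $u_\epsilon(x)$ be the point of the geodesic $qu(x)$ at distance $\varrho_\epsilon(x)$ from $q$. The function
$$c_\epsilon:=\sn\varrho_\epsilon/\sn\varrho=1-\epsilon\phi\cs\varrho+O(\epsilon^2)$$
extends continuously to $\{\varrho=0\}$. Triangle comparison and \eqref{cosine} give
$$G\big(|u_\epsilon(x)u_\epsilon(z)|\big)\ls G\big(\varrho_\epsilon(x)-\varrho_\epsilon(z)\big)+c_\epsilon(x)c_\epsilon(z)\Big[G\big(|u(x)u(z)|\big)-G\big(\varrho(x)-\varrho(z)\big)\Big].$$
Hence $u_\epsilon$ is a Sobolev map, and by \eqref{density},
\begin{align*}
e_{u_\epsilon}&\ls|\nabla\varrho_\epsilon|^2+c_\epsilon^2\big(e_u-|\nabla\varrho|^2\big)\\
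&=e_u-2\epsilon\big(\sn\varrho\,\ip{\nabla\varrho}{\nabla\phi}+\phi\cs\varrho\;e_u\big)+O(\epsilon^2)(1+e_u).
\end{align*}
Minimality and \eqref{trig} give the first inequality in \eqref{sub} and the last assertion.

As a function of $G$, $F$ has first derivative $\lambda$ and second derivative $\kappa\lambda^2/4$. Also $|\nabla G_y|^2\ls4G_ye_u/\lambda_y$ and $\kappa\lambda G=4(\lambda-1)$. The chain rule therefore gives $\LL_{F_y}\gs(2-6|\lambda_y-1|)e_u$. Finally, $|\lambda-1|=|\ee^{\kappa F/4}-1|\ls|\kappa|F/3$.
\end{proof}

\subsection{A family of auxiliary functions}$\ $

For $x\in B$ and $0<t\ls1$, define
$$E_t(x):=P_t(\chi F_x)(x)=\int p_t(x,y)\chi(y)F(x,y)\,d\m(y).$$

\begin{prop}\label{prop-id}
The function $E_t$ is continuous, bounded and in $W^{1,2}(B)$. For $\phi\in\Lip_c(B)$ we have $\LL_{E_t}(\phi)=I_1+I_2+I_3$, where
\begin{align*}
I_1&:=\int\chi(y)\,\LL_{F_y}\big(\phi\,p_t(\cdot,y)\big)\,d\m(y),\\
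I_2&:=\int\phi(x)\,\Delta P_t(\chi F_x)(x)\,d\m(x),\\
I_3&:=-4\int\phi(x)\,\ip{A_x}{dP_tw_x(x)}\,d\m(x).
\end{align*}
\end{prop}

\begin{proof}
Write $p=p_t(\cdot,y)$. The functions $pF_y$, $y\in\supp\chi$, are bounded in $W^{1,2}(B)$ and jointly continuous. So $E_t$ is their Bochner integral in $W^{1,2}(B)$ against $\chi\m$. For fixed $y$, the Leibniz rule and $\Delta p=\partial_tp$ give
$$\LL_{pF_y}(\phi)=\LL_{F_y}(\phi p)+\int\phi F_y\,\partial_tp+2\int\phi\ip{\nabla p}{\nabla F_y}.$$
Multiply by $\chi(y)$ and integrate. By \eqref{lin1} and Fubini's theorem, the last term becomes
$$-4\int\phi(x)\int\ip{a_t(x,y)}{A_xw_x(y)}\,d\m(y)\,d\m(x)=I_3.\qedhere$$
\end{proof}

To handle $I_2$, note that for $f\in W^{1,2}(B)$, $z\in X$ and $p=p_t(z,\cdot)$,
\begin{equation}\label{cut}
\Delta P_t(\chi f)(z)=\LL_f(\chi p)+\int\ip{\nabla\chi}{p\nabla f-f\nabla p}.
\end{equation}
For $z$ in a compact subset of $B'$, the last integral is $O(t^2)\|f\|_{W^{1,2}(B)}$.

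\subsection{Lipschitz continuity}$\ $

\begin{prop}\label{prop-lip}
The map $u$ is locally Lipschitz.
\end{prop}

\begin{proof}
Let $U=B_{x_0}(r_0/4)$ and $0\ls\phi\in\Lip_c(U)$. Put $a=|du|(x)$, $b=|du|(y)$, $\lambda=\lambda(x,y)$ and $\sigma=|\kappa|F(x,y)\ls1/20$. We estimate $I_1$ and $I_2$ by \eqref{sub} and \eqref{cut}, and $I_3$ by \eqref{be1}. This gives
$$\LL_{E_t}(\phi)\gs\iint\phi(x)\chi(y)p_t(x,y)\big[2(1-\sigma)(a^2+b^2)-4\ee^{-Kt}\lambda ab\big]-Ct\int\phi\,(1+e_u).$$
Minimize the bracket in $b$ and use $\lambda^2\ls1+\sigma$. The bracket is then at least
$$2a^2\Big(1-\sigma-\frac{\ee^{-2Kt}\lambda^2}{1-\sigma}\Big)\gs-(10\sigma+Ct)\,a^2 .$$
Therefore $\LL_{E_t}\gs-10|\kappa|e_uE_t-C_1t(1+e_u)$ on $U$.

We remove the potential by dividing by a super-solution, as in \cite{ser,gen}. Put
$$z:=E_t/t+C_1F_{x_0},\qquad h:=1-10|\kappa|F_{x_0}\in[\tfrac12,1].$$
Since $\LL_{F_{x_0}}\gs e_u$, we have $\LL_z\gs-10|\kappa|e_uz-C_1$ and $\LL_h\ls-10|\kappa|e_u$. Hence
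$$-\int h^2\ip{\nabla(z/h)}{\nabla\phi}=\LL_z(h\phi)-\LL_h(z\phi)\gs-C_1\int\phi .$$
Moser iteration needs only the doubling and Poincar\'e properties (see \cite{st95}). It gives
\begin{equation}\label{moser}
\sup_{B_{x_0}(r_0/8)}E_t/t\ls C\Big(1+\int_UE_t/t\Big).
\end{equation}

Let $M\in L^2(B)$ be the maximal function of $|du|1_{B_{x_0}(20r_0)}$. Apply \cite[Theorem 3.2]{hk} to $d_Y(u,q)$ for $q$ in a countable dense subset of $u(B)$. We obtain
$$d_Y(u(x),u(y))\ls Cd(x,y)\big(M(x)+M(y)\big)\qquad\text{for a.e.\ }x,y\in B.$$
By \eqref{kernel}, the right side of \eqref{moser} is therefore bounded independently of $t$. The lower bound in \eqref{gauss}, with $t=r^2$, now yields
$$\fint_{B_x(r)}d^2_Y(u(x),u(y))\,d\m(y)\ls Cr^2$$
for all $x\in B_{x_0}(r_0/8)$ and all small $r$. For nearby points $x,x'$, let $r=d(x,x')$ and average the triangle inequality over $y\in B_x(r)\subset B_{x'}(2r)$. By doubling, $d_Y(u(x),u(x'))\ls Cr$.
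\end{proof}

\section{The Bochner inequality}

After shrinking $B$, we may assume that $u$ is Lipschitz on $B$. Then $|dw_x|\ls C$ uniformly in $x$.

\subsection{Expansion of the Laplacian of $E_t$}$\ $

We return to Proposition \ref{prop-id}, this time keeping what is lost in each inequality. Let
$$\mu_x:=\LL_{G_x}-(2-\kappa G_x)e_u\,\m,\qquad\delta_x:=\lambda_x^2e_u-|d(\Lambda_x\circ u)|^2 .$$
By \eqref{sub}, $\mu_x$ is a nonnegative measure on $B$. By \eqref{lin3}, $\delta_x\gs e_x^\perp\gs0$. We define four functions on $B'$, all nonnegative almost everywhere:
\begin{align*}
\alpha_t(x)&:=P_t(\chi\delta_x)(x),&\beta_t(x)&:=\DD_t(w_x)(x),\\
\gamma_t(x)&:=|dP_tw_x(x)-A_x|^2,&M_t(x)&:=P_t(\chi\mu_x)(x).
\end{align*}

\begin{prop}\label{prop-budget}
Let $0\ls\phi\in\Lip_c(B')$ with $\Delta\phi\in L^\infty$. Then
\begin{equation}\label{budget}
\limsup_{t\to0}\frac1{2t}\int\phi\Big(\alpha_t+\beta_t+\gamma_t+\frac{M_t}2\Big)\ls\frac12\int e_u\Delta\phi-\int\phi\Big(Ke_u-\kappa\big(e_u^2-|\pi_u|^2\big)\Big).
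\end{equation}
In particular, for each open $U\subset\subset B'$ and all small $t$,
\begin{equation}\label{Ot}
\int_U(\alpha_t+\beta_t+\gamma_t+M_t)\ls Ct .
\end{equation}
\end{prop}

\begin{proof}
Write $F=G+H$. Then $H=\frac\kappa8G^2+O(G^3)$, $|H_x|\ls Cd_x^4$ and $|\nabla H_x|\ls Cd_x^3$. We split $I_1$ and $I_2$ accordingly.

\smallskip
\noindent(i) \emph{The contribution of $H$.} Let $h(t):=\iint\phi(x)\chi(y)p_t(x,y)H(x,y)$. The contribution of $H$ to $I_2$ is $h'(t)$. With $p=p_t(\cdot,y)$, we can also write
$$h'(t)=-\int\chi(y)\int\ip{\nabla(\phi H_y)}{\nabla p}.$$
So, by \eqref{kernel}, the contribution of $H$ to $I_1$ is
$$h'(t)-\int\chi(y)\int\ip{\nabla\phi}{p\nabla H_y-H_y\nabla p}=h'(t)+O(t^{3/2}).$$
By Lemma \ref{lem-mom}, $h(t)=ct^2+o(t^2)$ with $c=\frac\kappa2\int\phi(e_u^2+2|\pi_u|^2)$. By \eqref{kernel}, $|h''|\ls C$, so
$$h(t+\epsilon t)-h(t)=\epsilon th'(t)+O(\epsilon^2t^2).$$
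Divide by $\epsilon t^2$, let $t\to0$ and then $\epsilon\to0$. This gives $h'(t)=2ct+o(t)$. The total contribution of $H$ is
$$2\kappa t\int\phi\big(e_u^2+2|\pi_u|^2\big)+o(t).$$

\noindent(ii) \emph{The contribution of $G$.} By \eqref{sub} and Lemma \ref{lem-mom}, the contribution to $I_1$ is at least
$$\int\phi\big(2e_u-2\kappa te_u^2\big)+o(t).$$
By \eqref{cut} and Lemma \ref{lem-mom}, the contribution to $I_2$ equals
$$\int\phi\big(2P_t(\chi e_u)-2\kappa te_u^2+M_t\big)+o(t).$$

\noindent(iii) \emph{The term $I_3$.} By the definitions of $\gamma_t$ and $\beta_t$,
$$-2\ip{A_x}{dP_tw_x(x)}=\gamma_t(x)+\beta_t(x)-e_u(x)-\ee^{-2Kt}P_t|dw_x|^2(x).$$
On $B'$ we have $|dw_x|^2=\lambda_x^2e_u-\delta_x$, and $\lambda_x^2=1+\frac\kappa2G_x+O(d_x^4)$. Lemma \ref{lem-mom} gives
$$I_3=\int\phi\Big(2\ee^{-2Kt}\alpha_t+2\beta_t+2\gamma_t-2e_u-2P_t(\chi e_u)+4Kte_u-2\kappa te_u^2\Big)+o(t).$$

Adding (i)--(iii), we find
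$$\LL_{E_t}(\phi)\gs\int\phi\Big(2\ee^{-2Kt}\alpha_t+2\beta_t+2\gamma_t+M_t+4Kte_u-4\kappa t\big(e_u^2-|\pi_u|^2\big)\Big)+o(t).$$
The left side equals $\int E_t\Delta\phi=2t\int e_u\Delta\phi+o(t)$. Dividing by $4t$ proves \eqref{budget}. For \eqref{Ot}, take $\phi$ from Fact \ref{fact-rcd}(1).
\end{proof}

The left side of \eqref{budget} is nonnegative, so Question \ref{ques} is already answered. It remains to show that this left side dominates the Hessian.

\subsection{The Hessian term}$\ $

\begin{proof}[Proof of Theorem \ref{main}]
Fix an open set $U\subset\subset B'$. We divide the argument into five steps.

\medskip
\noindent\emph{Step 1. Averaged tensors.}

On $(0,t)\times U\times X$ consider the measure and the function
$$d\nu_t:=t^{-1}p_{t-s}(x,y)\,ds\,d\m(x)\,d\m(y),\qquad v=v_{x,s}(y):=P_sw_x(y).$$
Derivatives of $v$ are always taken in $y$, and a dot denotes the scalar product of its values. The mass of $\nu_t$ is $\m(U)$, and its $y$-marginal is at most $\m$. By \eqref{be1}, \eqref{be2} and \eqref{Ot},
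\begin{equation}\label{L2}
|dv|\ls C,\qquad\int\big(|\nabla^2v|^2+|\Delta v|^2\big)\,d\nu_t\ls C .
\end{equation}
For a function $T(s,x,y)$ put $[T]_t(y):=t^{-1}\int_0^t\int_Up_{t-s}(x,y)T\,d\m(x)\,ds$. Define
$$\pi^t_{jk}:=[\nabla_jv\cdot\nabla_kv]_t,\qquad\Gamma^t_{ijk}:=[\nabla^2_{ij}v\cdot\nabla_kv]_t,\qquad\tau^t_k:=[\Delta v\cdot\nabla_kv]_t .$$
By \eqref{L2} and the Cauchy--Schwarz inequality, $\pi^t$ is bounded in $L^\infty$, while $\Gamma^t$ and $\tau^t$ are bounded in $L^2$. From now on $t\to0$ along a sequence for which $\Gamma^t\rightharpoonup\Gamma$ and $\tau^t\rightharpoonup\tau$ in $L^2(U)$. Clearly $\Gamma_{ijk}=\Gamma_{jik}$.

\medskip
\noindent\emph{Step 2. Sobolev regularity of $\pi_u$ and $e_u$.}

Fix $f\in\TT$ and put $q:=\chi\,\pi_u(\nabla f,\nabla f)$. By \eqref{be3}, \eqref{Ot} and $\int\DD_s(f)\ls Cs$, for small $r,s>0$ we have
\begin{equation}\label{offdiag}
\int_UP_r\big(\DD_s(w_x)+\DD_s(f)\big)(x)\,d\m(x)\ls C(r+s).
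\end{equation}
On $B'$, the matrix $\lambda_x^2\pi_u-dw_x^Tdw_x$ is nonnegative by \eqref{lin3}, and its trace is $\delta_x$. For $x\in U$, the function $d_x$ has a positive lower bound outside $B'$. Hence, on all of $X$,
$$\big||dw_x(\nabla f)|^2-q\big|\ls C(\chi\delta_x+d_x^2).$$
Combining this with Lemma \ref{lem-comm}, \eqref{offdiag} and the bound \eqref{Ot} for $\alpha_{r+s}$, we obtain
\begin{equation}\label{close}
\int_UP_r\Big(\big||dv_{x,s}(\nabla f)|^2-P_sq\big|\Big)(x)\,d\m(x)\ls C(r+s).
\end{equation}
Note that $P_sq$ does not depend on $x$.

With $r=t-s$, \eqref{close} shows that $\pi^t(\nabla f,\nabla f)$ differs from $t^{-1}\int_0^t(P_{t-s}1_U)P_sq\,ds$ by $O(t)$ in $L^1$. So it converges to $q$ in $L^1(U)$. By polarization, and because gradients of $\TT$ generate the tangent module,
\begin{equation}\label{piconv}
\pi^t\to\pi_u\quad\text{boundedly and in measure on }U.
\end{equation}

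Now let $V$ be a bounded vector field with bounded divergence and compact support in $U$. By \eqref{kernel},
\begin{equation}\label{divp}
\big|\dv\big(p_r(x,\cdot)V\big)\big|\ls Cr^{-1/2}p_{2r}(x,\cdot).
\end{equation}
We use \eqref{leibniz}, integrate by parts in $y$, and apply \eqref{close} with $r=2(t-s)$:
\begin{align*}
2\int\big(\Gamma^t&(V,\nabla f,\nabla f)+\pi^t(\nabla^2f\,V,\nabla f)\big)=\int V\big(|dv(\nabla f)|^2\big)\,d\nu_t\\
&=-\frac1t\int_0^t\!\int\dv\big((P_{t-s}1_U)V\big)\,P_sq\;d\m\,ds+O\Big(\int_0^t\frac{ds}{\sqrt{t-s}}\Big).
\end{align*}
On $\supp V$ we have $P_r1_U\to1$ and $\nabla P_r1_U=-\nabla P_r1_{X\setminus U}\to0$ uniformly as $r\to0$. Letting $t\to0$ gives
$$-\int q\dv V=2\int\big(\Gamma(V,\nabla f,\nabla f)+\pi_u(\nabla^2f\,V,\nabla f)\big).$$
The right side is at most $C\|V\|_2$. Taking $V=\psi\nabla P_{2\epsilon}(\psi q)$ with $\psi\in\Lip_c(U)$, we see that $\|\nabla P_\epsilon(\psi q)\|_2$ stays bounded as $\epsilon\to0$. Thus $q\in W^{1,2}_{\rm loc}(U)$, and \eqref{christ} holds. By uniqueness, the tensors $\Gamma$ obtained on different sets $U$ agree. So $\pi_u$ is of class $W^{1,2}_{\rm loc}$.

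The estimate \eqref{close} also holds with $|dv_{x,s}|^2$ and $\chi e_u$ in place of $|dv_{x,s}(\nabla f)|^2$ and $q$; here the definition of $\DD_s$ replaces Lemma \ref{lem-comm}. The same argument then gives
\begin{equation}\label{grade}
e_u\in W^{1,2}_{\rm loc}(U),\qquad\tfrac12\nabla_ie_u=\sum_j\Gamma_{ijj}.
\end{equation}

\medskip
\noindent\emph{Step 3. The limit $\tau$ vanishes.}

It suffices to show that $\int\tau(V)=0$ for $V=\psi\nabla f$ with $\psi\in\Lip_c(U)$ and $f\in\TT$. Put $z_x:=dw_x(\nabla f)$, and consider the five uniformly bounded functions
$$dv_{x,s}(\nabla f)(y),\qquad P_sz_x(y),\qquad P_tz_x(x),\qquad dP_tw_x(\nabla f)(x),\qquad A_x\nabla f(x).$$
Each consecutive difference tends to $0$ in $L^2(\nu_t)$. For the first difference, use Lemma \ref{lem-comm} and \eqref{offdiag}. For the second, Jensen's inequality gives
$$P_{t-s}\big(|P_sz_x-P_tz_x(x)|^2\big)(x)\ls\Var_t(z_x)(x).$$
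So the second and third differences are controlled by Lemma \ref{lem-comm} and the bound \eqref{Ot} for $\beta_t$. The fourth is controlled by the bound for $\gamma_t$. Also $\psi(x)-\psi(y)\to0$ in $L^2(\nu_t)$.

In view of \eqref{L2}, we may therefore replace $dv(V)(y)$ by $A_xV(x)$ in $\int\tau^t(V)=\int\Delta v\cdot dv(V)\,d\nu_t$. Since $P_{t-s}\Delta P_s=\Delta P_t$, we get $\int\tau^t(V)=J_t+o(1)$, where, by \eqref{lin1},
$$J_t:=\int_U\Delta P_tw_x(x)\cdot A_xV(x)\,d\m(x)=-\frac12\iint\partial_tp_t(x,y)\,\chi(y)\,\ip{\nabla F_y}{V}(x).$$

Let $r=t/2$ and
$$S(x,z):=\Delta P_r(\chi F_x)(z)=\int\partial_rp_r(z,y)\chi(y)F(x,y)\,d\m(y).$$
Insert $\partial_tp_t(x,y)=\int p_r(x,z)\,\partial_rp_r(z,y)\,d\m(z)$ into $J_t$, and integrate by parts in $x$. This gives
$$J_t=\frac12\iint\dv\big(p_r(z,\cdot)V\big)(x)\,\Big(S(x,z)-2P_r(\chi e_u)(z)\Big)\,d\m(x)\,d\m(z).$$
The subtracted term does not depend on $x$, so it does not change the integral.

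We split $F_x=G_x+H_x$, and use \eqref{cut} for $G_x$ and \eqref{kernel} for $H_x$. For $x\in U$ we have $|\nabla\chi|\ls Cd_x^4$, and hence
$$\big|S(x,\cdot)-2P_r(\chi e_u)\big|\ls P_r(\chi\mu_x)+CP_{2r}\big(d_x^2+r^{-1}d_x^4\big).$$
By \eqref{divp}, \eqref{kernel} and \eqref{Ot},
$$|J_t|\ls Cr^{-1/2}\Big(\int_UM_{3r}+r\Big)\ls C\sqrt t .$$
Therefore $\tau=0$.

\medskip
\noindent\emph{Step 4. Proof of \eqref{bochner}.}

Let $\phi$ be as in Proposition \ref{prop-budget}, with support in $U$. By \eqref{be2},
$$\frac1{2t}\int\phi\,\beta_t\gs\ee^{-2|K|t}\int\phi(x)\,\QQ(v)\,d\nu_t .$$
For any bounded vector fields $\xi_{ij}$ and $\xi$,
$$\QQ(v)\gs\sum_{i,j}\Big(2\nabla^2_{ij}v\cdot dv(\xi_{ij})-|dv(\xi_{ij})|^2\Big)+2(\tr\nabla^2v-\Delta v)\cdot dv(\xi)-(N-n)|dv(\xi)|^2 .$$
The right side is bounded in $L^2(\nu_t)$. So, after inserting it, we may replace $\phi(x)$ by $\phi(y)$ with an error $o(1)$. Using \eqref{piconv} and $\tau=0$, we see that $\liminf\frac1{2t}\int\phi\beta_t$ is at least
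$$\int\phi\Big[\sum_{i,j}\big(2\Gamma_{ij\,\cdot}(\xi_{ij})-\pi_u(\xi_{ij},\xi_{ij})\big)+2\sum_i\Gamma_{ii\,\cdot}(\xi)-(N-n)\pi_u(\xi,\xi)\Big].$$
Take a dense sequence of values of $(\xi_{ij},\xi)$ that starts with $0$. At each point choose the best of its first $k$ terms, and let $k\to\infty$. Monotone convergence gives
$$\liminf\frac1{2t}\int\phi\,\beta_t\gs\int\phi\Big(|\nabla^\top du|^2+\frac{|\tr\nabla^\top du|^2}{N-n}\Big).$$
If $N=n$, finiteness of the left side forces $\sum_i\Gamma_{ii\,\cdot}=0$ where $\phi>0$. Next, $\delta_x\gs e^\perp_x$ and Fatou's lemma give
$$\liminf\frac1{2t}\int\phi\,\alpha_t\gs\int\phi\,|\nabla^\perp du|^2 .$$
Insert both bounds into \eqref{budget}. We conclude that the Hessian terms are locally integrable, and that \eqref{bochner} holds when tested with $\phi$.

A general $0\ls\phi\in\Lip_c(U)$ is the limit, uniformly and in $W^{1,2}$, of the admissible functions $\zeta P_\epsilon\phi$, with $\zeta$ from Fact \ref{fact-rcd}(1). Since $e_u\in W^{1,2}_{\rm loc}$, \eqref{bochner} holds on $U$. A partition of unity extends it to $\Omega$.

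\medskip
\noindent\emph{Step 5. Proof of \eqref{kato}.}

This is the classical algebra behind the refined Kato inequality. Since $|\nabla^\top du|<\infty$ a.e., we can write $\Gamma_{ijk}=\sum_aS^a_{ij}A_{ak}$ with symmetric matrices $S^a$ such that
$$\sum_a|S^a|^2=|\nabla^\top du|^2,\qquad\sum_a(\tr S^a)^2=|\tr\nabla^\top du|^2 .$$
Let $s_1,\dots,s_n$ be the eigenvalues of a symmetric matrix $S$, with $\tr S=0$ if $N=n$. The Cauchy--Schwarz inequality, applied to $s_1=\tr S-\sum_{j\gs2}s_j$, gives
$$s_1^2\ls(N-1)\Big(\frac{(\tr S)^2}{N-n}+\sum_{j\gs2}s_j^2\Big),\quad\text{and so}\quad\frac N{N-1}\|S\|^2_{\rm op}\ls|S|^2+\frac{(\tr S)^2}{N-n}.$$
By \eqref{grade}, $\frac14|\nabla e_u|^2\ls e_u\sum_a\|S^a\|^2_{\rm op}$. Hence $|\nabla\sqrt{e_u+\epsilon}|^2\ls\sum_a\|S^a\|_{\rm op}^2$. Letting $\epsilon\to0$, we get $|du|\in W^{1,2}_{\rm loc}$ and \eqref{kato}. Together with Proposition \ref{prop-lip}, this proves the theorem.
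\end{proof}

\subsection{Gradient estimates}$\ $

\begin{proof}[Proof of Theorem \ref{grad}]
Fix $x_0\in\Omega$ and $R<R(x_0)$. It suffices to prove the bounds with $R$ in place of $R(x_0)$. They are invariant under scaling of $X$, so we assume $R=1$. Put $B=B_{x_0}(1)$; then $e_u$ is bounded on $B$. On $B$ define
$$\psi:=\eta(1-d_{x_0}^2),\qquad\eta(s):=\frac{s^2}{s+\delta},\qquad\delta:=\frac4{\sqrt N}.$$
For $s>0$ we have $0\ls\eta'\ls1$, $\eta''\gs0$ and $(\eta')^2/\eta=(s+2\delta)^2/(s+\delta)^3\ls4/\delta$. With Fact \ref{fact-rcd}(2), this gives
$$\LL_\psi\gs-2\big(N+\sqrt{NK^-}\big),\qquad\frac{|\nabla\psi|^2}\psi\ls\frac{16}\delta,\qquad\psi\ls\psi(x_0)=\frac1{1+\delta}.$$
Let $c=0$ in case (i) and $c=\theta|\kappa|$ in case (ii). By Theorem \ref{main},
$$\tfrac12\LL_{e_u}\gs\big|\nabla|du|\big|^2-K^-e_u+ce_u^2 .$$
Also $\ip{\nabla\psi}{\nabla e_u}\gs-\psi|\nabla|du||^2-e_u|\nabla\psi|^2/\psi$. The Leibniz rule therefore yields, on $B$,
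\begin{equation}\label{bern}
\LL_{\psi e_u}\gs2e_u(c\,\psi e_u-\Theta),\qquad\Theta:=N+\sqrt{NK^-}+\frac{16}\delta+\frac{K^-}{1+\delta}.
\end{equation}
By the choice of $\delta$,
\begin{equation}\label{theta}
\frac\Theta{\psi(x_0)}=(\sqrt N+4)^2+(\sqrt N+4)\sqrt{K^-}+K^-\ls\big(\sqrt N+4+\sqrt{K^-}\big)^2 .
\end{equation}

In case (i), if $B=X$, then testing Lemma \ref{lem-sub} with the constant $1$ gives $e_u=0$. Suppose $B\ne X$. By \eqref{bern} and Lemma \ref{lem-sub}, the function
$$z:=\psi e_u+\Theta\big(d_Y^2(u,o)-\rho^2\big)$$
satisfies $\LL_z\gs0$. For $\epsilon>0$, the function $(z-\epsilon)_+$ has compact support in $B$. Testing with it shows that its gradient vanishes, so it is zero. Hence
$$\psi e_u\ls\Theta\big(\rho^2-d_Y^2(u,o)\big)\qquad\text{a.e.\ on }B.$$

In case (ii), test \eqref{bern} with $z:=(\psi e_u-\Theta/c)_+$, which has compact support in $B$. We get $-\int|\nabla z|^2\gs2c\int e_uz^2$. Hence $\psi e_u\ls\Theta/c$ a.e.\ on $B$.

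In both cases, \eqref{theta} shows that the essential upper limit of $|du|$ at $x_0$ obeys the asserted bound. Since $x_0$ is arbitrary, the bound holds for $|du|$ at its Lebesgue points. It holds for $\Lip u(x_0)$ by Fact \ref{fact-rcd}(3), applied to $d_Y(u,u(x_0))$.
\end{proof}

\end{document}
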